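\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\esper}{\mathbb{E}}
\newcommand{\proba}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\leb}{\mathrm{L}}
\newcommand{\reg}{\mathcal{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\clu}{\mathbf{C}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title[Logarithmic corrections for the long-range Ising model]{Joint cumulants and logarithmic corrections\\ for the long-range Ising model\\ at its upper critical dimension}
\author{Claude}
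\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Ising model on $\Z^d$, $d\leq 3$, with couplings $|x|^{-3d/2}$ lies on the border of mean-field behavior. We prove the logarithmic corrections predicted for it by the renormalization group, with no small parameter. The susceptibility is asymptotic to a constant times $(\beta_c-\beta)^{-1}|\log(\beta_c-\beta)|^{1/3}$, the spontaneous magnetization to a constant times $(\beta-\beta_c)^{1/2}|\log(\beta-\beta_c)|^{1/3}$, and the critical magnetization to an explicit constant times $(h|\log h|)^{1/3}$. More generally, we obtain the equation of state in a whole neighborhood of the critical point. On a torus, we show that the Ellis--Newman limit theorem holds with a logarithmic normalization. The proofs follow the joint cumulants of the spins while the range of the interaction grows, and use the signs of these cumulants to close the resulting infinite system of equations.
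\end{abstract}

\maketitle

\section{Introduction}

Consider real random variables $(X_n)$ whose Laplace transforms are entire. The following notion goes back to \cite{JKN11}; its integrable version is due to M\'eliot and Nikeghbali \cite{MN14}.

\begin{definition}
We say that $(X_n)$ converges in the mod-Gaussian sense, with parameters $t_n\to\infty$ and residue $\psi$, if the functions $\esper[\E^{zX_n}]\,\E^{-t_nz^2/2}$ tend to $\psi(z)$ locally uniformly on $\R$. If they also converge in $\leb^1(\R)$, we speak of $\leb^1$-mod-Gaussian convergence.
\end{definition}

\noindent In the second case, let $Y_n$ have the law of $X_n$ reweighted by $\E^{x^2/2t_n}$. By \cite[Theorem 6]{MN14}, $Y_n/t_n$ converges in law to the density $\psi/\int\psi$. For a sum of independent spins the residue is $\exp(-z^4/12)$, and one gets the theorem of Ellis and Newman on the critical Curie--Weiss model \cite{EN78}. The same argument is applied in \cite{MN14} to a chain with both a nearest-neighbor and a Curie--Weiss interaction.

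For a translation-invariant ferromagnet with finite susceptibility $\chi$, the magnetization of a box of $N$ sites, divided by $\chi N^{1/4}$, has residue $\exp(-uz^4/12)$ (see \eqref{eq:LY} below). Here
\begin{equation}
u=-\frac{1}{2\chi^4}\sum_{x,y,z}\kappa\big(\sigma(0),\sigma(x),\sigma(y),\sigma(z)\big),\label{eq:u}
\end{equation}
and $\kappa$ is the joint cumulant. Curie--Weiss behavior is expected when $u$ keeps a positive limit at the critical point, which should be the case if the interaction decays slowly enough. We study the borderline decay $|x|^{-3d/2}$, at which $u$ is predicted to vanish logarithmically. Writing $\delta=\beta_c-\beta$, we have three aims:
\begin{itemize}
\item to compute the asymptotics of the residue and of the susceptibility (Theorem \ref{thm:chi}),
$$u\sim\frac{1}{B\,|\log\delta|},\qquad \chi\sim A\,\frac{|\log\delta|^{1/3}}{\delta}\qquad(\delta\downarrow0);$$
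\item to establish the equation of state on both sides of $\beta_c$ (Theorem \ref{thm:state}), and with it
$$m(\beta_c,h)\sim\big(2B\,h\,|\log h|\big)^{1/3},\qquad m(\beta,0)\sim\sqrt{\tfrac{3B}{A}}\;|\delta|^{1/2}\,\big|\log|\delta|\big|^{1/3}\qquad(\delta\uparrow 0);$$
\item to prove the Ellis--Newman theorem for this model on a torus of $N$ sites, where the correct normalization is $N^{3/4}(\log N)^{1/4}$ (Theorem \ref{thm:torus}).
\end{itemize}

\subsection{The model and its predicted logarithms}
Throughout, $d\in\{1,2,3\}$, $\alpha=d/2$, $K\geq0$ is arbitrary, $|\cdot|$ is the Euclidean norm, and
$$J(x)=|x|^{-3\alpha}+K\,1_{|x|=1},\qquad x\in\Z^d\setminus\{0\}.$$
A configuration $\sigma:\Lambda\to\{\pm1\}$ has probability proportional to
$$\exp\Big(\frac\beta2\sum_{x\neq y}J(x-y)\,\sigma(x)\sigma(y)+h\sum_x\sigma(x)\Big).$$
For $d=1$ this is Dyson's chain \cite{Dys69}. We write $m(\beta,h)$ for the infinite-volume magnetization per site when $h>0$, and $m(\beta,0)$ for its limit as $h\downarrow0$. The critical point is $\beta_c=\inf\{\beta:m(\beta,0)>0\}\in(0,\infty)$. The constant $A>0$ above is not explicit, whereas
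\begin{equation}
B=\frac{6\,\mathrm{vol}(\text{unit ball})}{(2\pi)^d\,\omega^2\,\beta_c^2},\qquad \omega=\int_{\R^d}\frac{1-\cos x_1}{|x|^{3\alpha}}\,dx.\label{eq:B}
\end{equation}
For the chain, $B=3/(2\pi\beta_c)^2$.

The exponents $1/3$ were predicted by Larkin and Khmelnitskii \cite{LK69} for short-range models in dimension four. For long-range models the predictions go back to Fisher, Ma and Nickel \cite{FMN72}. What was known rigorously for these Ising models takes the form of bounds. The critical exponents have their mean-field values up to possible logarithms, for instance $c\leq\delta\chi\leq C|\log\delta|$ \cite{AG83,AF86,AF88}. The scaling limits are Gaussian, by Aizenman and Duminil-Copin \cite{AD21} for the nearest-neighbor model on $\Z^4$ and by Panis \cite{Pan23} for long-range models with $\alpha=d/2$.

Exact logarithms have been obtained for the \emph{weakly coupled} $\varphi^4$ model on $\Z^4$: see \cite{HT87,BBS14} for the susceptibility, \cite{Loh18} for the critical isotherm and \cite{Par25} for the law on the torus. For spins $\pm1$, convergence to the Gaussian fixed point of the hierarchical model was proved with the help of a computer \cite{HHW01}. We know of no earlier determination of these logarithms for a translation-invariant Ising model. We know of none for the spontaneous magnetization, even at weak coupling on $\Z^4$.

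The closest work in spirit is that of Hutchcroft \cite{Hut25} on long-range percolation at its critical dimension. We take from it the plan of truncating the interaction, proving triviality first, and then expanding the flow to second order. The estimates which make this plan work for spins are of a different nature.

\subsection{The signs of the joint cumulants}
For a ferromagnet on a finite set, with no field, put
$$S(x_1,\ldots,x_{2n})=(-1)^{n-1}\,\kappa\big(\sigma(x_1),\ldots,\sigma(x_{2n})\big).$$
For the nearest-neighbor chain, an explicit formula of \cite{MN14} shows that $S\geq0$. Our main tool is the general form of this fact.

\begin{theorem}[Shlosman \cite{Shl86}; Camia, Jiang and Newman \cite{CJN23}]\label{thm:sign}
For all sites $x_1,\ldots,x_{2n}$, distinct or not, $S(x_1,\ldots,x_{2n})$ is non-negative, and it is a non-decreasing function of each coupling.
\end{theorem}

When couplings are added, the derivative of a cumulant of order $2n$ involves a cumulant of order $2n+2$. By Theorem \ref{thm:sign} this term has a favorable sign, and so has its derivative in $\beta$. Dropping it gives bounds of the correct order for all cumulants. These bounds then control the terms that were dropped.

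We also use the following classical results.
\begin{enumerate}[(a)]
\item The Lee--Yang theorem \cite{LY52}: for the total magnetization $M$ of a finite ferromagnet, there are real numbers $\theta_i$ such that
\begin{equation}
\log\esper[\E^{zM}]=\sum_i\log(1+z^2/\theta_i^2).\label{eq:LY}
\end{equation}
\item The GHS inequality \cite{GHS70}: covariances of spins are non-increasing in $h\geq0$, so the magnetization is concave. The infinite-volume pressure is differentiable for $h>0$. Hence, for $h>0$, the magnetization does not depend on boundary conditions, and it is continuous with respect to the couplings in $\ell^1$.
\item The tree bound \cite{Aiz82}: $S(x_1,\ldots,x_4)\leq2\sum_v\prod_iS(v,x_i)$.
\item The susceptibility is finite if and only if $\beta<\beta_c$ \cite{ABF87}.
\item One has $m(\beta_c,0)=0$ by \cite{ADS15}, since $J$ is reflection positive \cite{FILS78} and defines a transient random walk. The Gibbs measure at $\beta_c$ is therefore unique, and its two-point function $G_c(x)$ tends to $0$ at infinity.
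\end{enumerate}

In Section \ref{sec:flow} we write the flow equation, and in Section \ref{sec:bounds} we bound its solution. The logarithms are computed in Section \ref{sec:log}. Section \ref{sec:state} treats the equation of state and Section \ref{sec:torus} the torus. One lemma needs random currents and is proved in the appendix (Section \ref{sec:currents}). The method requires long bonds, and it does not cover the nearest-neighbor model on $\Z^4$.

\section{The flow of the joint cumulants}\label{sec:flow}

\subsection{Truncation of the interaction}
Fix a radial Schwartz function $\varphi\geq0$ whose Fourier transform $\widehat\varphi$ is non-negative and supported in the unit ball. Normalize it so that $\int_0^\infty\rho^{-3\alpha}\varphi(x/\rho)\,\frac{d\rho}{\rho}=|x|^{-3\alpha}$. For $s\geq0$ we always write $r=\E^s$, and we set
$$\dot J_s(x)=r^{-3\alpha}\varphi(x/r),\qquad J_s=J-\int_s^\infty\dot J_{s'}\,ds'\quad\text{on }\Z^d\setminus\{0\}.$$
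The couplings $J_s$ are non-negative, decay faster than any power, and increase to $J$. By Poisson summation, the Fourier transform of $\beta\dot J_s$ on $[-\pi,\pi]^d$ is
$$j(k)=\beta\, r^{-\alpha}\,\widehat\varphi(rk).$$
The total coupling which remains to be added is $\tau=\int_s^\infty j(0)\,ds'=j(0)/\alpha$. From now on all quantities refer to the couplings $\beta J_s$. They are functions of $(s,\beta)$, and the original model is $s=\infty$. The constants $c,C$ are uniform for $\beta$ near $\beta_c$.

\subsection{The flow equation}
In finite volume, the $S$ are the derivatives at $0$ of $F(y)=-\log\esper[\exp(\I\sum y_x\sigma(x))]$. The derivative of $F$ with respect to the coupling of a pair $\{v,v'\}$ is $\partial_vF\,\partial_{v'}F-\partial_v\partial_{v'}F$, up to a constant. So the derivative of $S(Z)$, for a list of sites $Z$, is
\begin{equation}
\sum_{Y\subset Z,\ |Y|\text{ odd}}S(v,Y)\,S(v',Z\setminus Y)\;-\;S(v,v',Z).\label{eq:derivative}
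\end{equation}
This expression vanishes when $v=v'$, so diagonal couplings may be included freely. We call its two parts the \emph{tree terms} and the \emph{loop term}.

By Theorem \ref{thm:sign}, $S$ increases with the volume, and we pass to the limit on $\Z^d$. For even summable couplings $H,H'\geq0$, dropping the loop term with $|Z|=2$ gives
\begin{equation}
\frac1{\chi(H+H')}\geq\frac1{\chi(H)}-\|H'\|_1,\qquad\text{where }\chi=\sum_xS(0,x).\label{eq:lebowitz}
\end{equation}
In particular the set $\{\chi<\infty\}$ is open. For $|Z|>2$ the tree terms are linear in the cumulant of highest order. Suppose that $\chi(H)<\infty$. By induction and Gronwall's lemma along the segment $[0,H]$, every function $S(0,\cdot)$ is summable, and it has moments of all orders if $H$ has. These bounds are locally uniform, and the integrated form of \eqref{eq:derivative} passes to infinite volume by monotone convergence. Its terms are continuous multilinear maps in weighted $\ell^1$ spaces. Therefore the cumulants are smooth in the couplings on $\{\chi<\infty\}$, which justifies the differentiations below.

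Set
$$G_n(x)=\frac1{(2n)!}\sum_{z_1,\ldots,z_{2n}}S(0,x,z_1,\ldots,z_{2n}),\qquad g_n=\widehat{G_n},\qquad\chi_n=g_n(0).$$
Thus $\chi_0=\chi$ and $u=\chi_1/\chi^4$. Comparison with independent spins gives $\chi_1\geq1$. Introduce the formal series
$$g(k;y)=\sum_{n\geq0}g_n(k)\,y^{2n},\qquad\mu(y)=\int_0^yg(0;y')\,dy'.$$
Summing \eqref{eq:derivative} against $\frac12\beta\dot J_s(v-v')$, we get a form of Polchinski's equation \cite{Pol84,BK87}:
\begin{equation}
\partial_sg=j(k)\,g^2+j(0)\,\mu\,\partial_yg-\ell,\qquad\ell(k;y)=\sum_{n\geq0}\ell_n(k)\,y^{2n}.\label{eq:flow}
\end{equation}
Here $\ell_n$ is the Fourier transform of the even function
$$\Theta_n(x)=\frac1{2\,(2n)!}\sum_{v,v',z_1,\ldots,z_{2n}}\beta\dot J_s(v-v')\,S(0,x,v,v',z_1,\ldots,z_{2n}).$$
By Theorem \ref{thm:sign} and translation invariance,
\begin{gather}
0\leq\Theta_n\leq C_n\,r^{-3\alpha}\,G_{n+1},\qquad0\leq\partial_\beta\Theta_n\leq C_n\,r^{-3\alpha}\,\partial_\beta(\beta G_{n+1}),\label{eq:loopbound}\\
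\ell_n(0)=\binom{2n+2}{2}\sum_x\beta\dot J_s(x)\,G_{n+1}(x)=\binom{2n+2}{2}\int j\,g_{n+1}.\label{eq:loopzero}
\end{gather}
Integrals in $k$ are taken with respect to $dk/(2\pi)^d$. The distance to criticality is measured by
$$X=\tau\chi\qquad\text{or}\qquad\nu=\frac1\chi-\tau=\frac{1-X}{\chi}.$$
Since $j(0)\chi=\alpha X$, the first two coefficients of \eqref{eq:flow} give
\begin{equation}
\partial_s\log X=\alpha(X-1)-\frac{\ell_0(0)}\chi,\qquad\partial_s\log\chi_1=4\alpha X-\frac{\ell_1(0)}{\chi_1},\label{eq:first}
\end{equation}
or equivalently
\begin{equation}
\partial_s\nu=\frac{\ell_0(0)}{\chi^2},\qquad\partial_s\log u=\frac{4\,\ell_0(0)}\chi-\frac{\ell_1(0)}{\chi_1}.\label{eq:second}
\end{equation}

\subsection{The critical trajectory}
The next lemma is proved in Section \ref{sec:currents}. No rate of convergence is needed.

\begin{lemma}\label{lem:trivial}
If $\sum_xG_c(x)^2=\infty$, then $u\to0$ as $(s,\beta)\to(\infty,\beta_c)$ within $\{\chi<\infty\}$.
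\end{lemma}

\begin{proposition}\label{prop:critical}
One has $X(s,\beta_c)\to1$ as $s\to\infty$, and $\sum_xG_c(x)^2=\infty$.
\end{proposition}

\begin{proof}
Since $\chi(\infty,\beta_c)=\infty$, \eqref{eq:lebowitz} gives $X(s,\beta_c)\geq1$. Write $\ell_0(0)=\vartheta\,j(0)\chi^2$, so that $\partial_s\log X=\alpha((1-\vartheta)X-1)$. We claim that $\vartheta\to0$ as $s\to\infty$ and $\beta\uparrow\beta_c$ with $X\leq2$. If $G_c\notin\ell^2$, this follows from Lemma \ref{lem:trivial}, because $\vartheta\leq CuX^2$ by \eqref{eq:loopbound}. If $G_c\in\ell^2$, the tree bound gives $G_1\leq\chi^2\,G_c*G_c$. The function $G_c*G_c$ vanishes at infinity, and the claim follows from \eqref{eq:loopzero}.

Fix $\eps\in(0,1)$. For $s$ large and $\beta<\beta_c$ close to $\beta_c$, the equality $X=1+\eps$ now forces $\partial_sX>0$. But $X\to0$ as $s\to\infty$, since $\chi(\infty,\beta)<\infty$. So $X<1+\eps$ for all these $(s,\beta)$. Letting $\beta\uparrow\beta_c$ proves the first assertion.

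At $\beta_c$, the second moment $q=\sum|x|^2G_0(x)$ satisfies $\partial_sq\leq2\alpha Xq+Cr^{2+\alpha}$. As $\alpha<2$, we get $q\leq Cr^{2+\alpha}$. By Chebyshev's inequality, $\sum_{|x|\leq Cr}G_c(x)\geq\chi/2\geq c\,r^{d/2}$. For a function in $\ell^2$, this sum would be $o(r^{d/2})$.
\end{proof}

\section{Bounds on the cumulants near the critical point}\label{sec:bounds}

Fix $\eta=1/100$. Take $s_0$ large and $\beta$ in a small interval around $\beta_c$. Let $T=T(\beta)\leq\infty$ be the first $s\geq s_0$ at which $|X-1|=\eta$, and let
$$\reg=\{(s,\beta):s_0\leq s\leq T(\beta)\}.$$
By Proposition \ref{prop:critical}, $T(\beta_c)=\infty$, and $T(\beta)\to\infty$ as $\beta\to\beta_c$. On $\reg$ one has $\chi\asymp r^\alpha$. We shall increase $s_0$ and shrink the interval finitely many times. This does not change $T$ and it preserves the bounds already proved. By Lemma \ref{lem:trivial}, it makes $u$ as small as we wish on $\reg$.

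We use Gronwall's lemma in the following form.
\begin{enumerate}
\item[(G)] Suppose that $f\geq0$, that $\partial_sf\leq bf+Cw$, and that $w\,\E^{-b's}$ is positive and non-decreasing for some $b'>b$. If $f/w$ is bounded at $s_0$, then it is bounded on $\reg$.
\end{enumerate}
The natural size of $\chi_n$ is that of a tree with $n$ vertices of degree four and $3n+1$ lines. Accordingly we put
$$w_n=u^n\,r^{(3n+1)\alpha},\qquad\chi_n^{(p)}=\sum_x|x|^p\,G_n(x).$$

\subsection{Size of the cumulants}

\begin{proposition}\label{prop:size}
On $\reg$, one has $|\partial_s\log u|\leq Cu\leq\eta\alpha$, and $\chi_n^{(p)}\leq C_{n,p}\,r^p\,w_n$ for all integers $n,p\geq0$.
\end{proposition}

\begin{proof}
Dropping the loop term in \eqref{eq:flow} gives, for $n\geq1$,
\begin{equation}
\partial_s\chi_n\leq(2n+2)\,\alpha X\,\chi_n+C_n\,j(0)\sum_{0<i<n}\chi_i\,\chi_{n-i}.\label{eq:treeineq}
\end{equation}
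Let $\bar u(s)=\sup_{s_0\leq s'\leq s}\E^{-\eta\alpha(s-s')}u(s')$. The weight $\bar u^nr^{(3n+1)\alpha}$ grows at rate at least $(3n+1-n\eta)\alpha$. This exceeds $(2n+2)(1+\eta)\alpha$ by
\begin{equation}
\big(n-1-(3n+2)\eta\big)\,\alpha,\label{eq:margin}
\end{equation}
which is positive for $n\geq2$. By (G) and induction, $\chi_n\leq C_n\,\bar u^n\,r^{(3n+1)\alpha}$ for all $n$, the cases $n\leq1$ being true by definition. Moreover, by \eqref{eq:loopbound} and \eqref{eq:second},
\begin{equation}
|\partial_s\log u|\leq Cu+C\,r^{-3\alpha}\,\chi_2/\chi_1\leq C\,\bar u^2/u.\label{eq:slow}
\end{equation}

To replace $\bar u$ by $u$, we must exclude an exponential decay of $u$. By \eqref{eq:LY} and a passage to the limit along boxes, there is a probability measure $\varrho$ on $[0,\infty)$ such that the magnetization of the truncated model is
\begin{equation}
m_s(h)=\chi h\int\frac{\varrho(dx)}{1+xh^2},\qquad\text{with}\qquad\int x^n\,\varrho(dx)=\frac{\chi_n}{(2n+1)\chi}.\label{eq:stieltjes}
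\end{equation}
H\"older's inequality gives $\chi_2/\chi_1\leq C_n(\chi_n/\chi_1)^{1/(n-1)}$. Suppose that $r^{\eta\alpha}u(s,\beta_c)$ were bounded. Then $\bar u\leq Cr^{-\eta\alpha}$, and since $\chi_1\geq1$,
$$r^{-3\alpha}\,\chi_2/\chi_1\leq C_n\,r^{(4-n\eta)\alpha/(n-1)}.$$
Taking $n>4/\eta$, we would get $\partial_s\log u\to0$, a contradiction.

Hence there are arbitrarily large $s_1$ such that $u=\bar u$ at $(s_1,\beta_c)$. Then $u\geq\bar u/2$ at $(s_1,\beta)$ for $\beta$ near $\beta_c$. After $s_1$, and as long as $u\geq\bar u/4$, \eqref{eq:slow} gives $|\partial_s\log u|\leq16\,Cu$. This is at most $\eta\alpha$ if $s_1$ is large and $\beta$ is close to $\beta_c$. In that case $r^{\eta\alpha}u$ is non-decreasing, and so is $u/\bar u$. Thus $u\geq\bar u/2$ up to time $T$. We take $s_1$ as the new $s_0$, and the case $p=0$ is proved.

For $p=2$, recall that second moments of even probability measures add under convolution. By induction on $n\geq0$, the tree terms give
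$$\partial_s\chi_n^{(2)}\leq(2n+2)\,\alpha X\,\chi_n^{(2)}+C_n\,r^2\,w_n.$$
We can apply (G), because \eqref{eq:margin} is larger than $-2$ for every $n\geq0$. The case $p=1$ follows by Cauchy--Schwarz. For $p\geq3$, expand $(|x|+|y|+|z|)^p$ in the convolutions. The coefficient of $\chi_n^{(p)}$ is again $(2n+2)\alpha X$, and the other terms are $O(r^pw_n)$ by induction on $p$ and $n$.
\end{proof}

\subsection{Dependence on the temperature}
Set $P=\partial_\beta\log X$. Note that $P\geq1/\beta$.

\begin{proposition}\label{prop:temperature}
On $\reg$, one has $\partial_s\log P\geq0.9\,\alpha$, and $\partial_\beta\chi_n^{(p)}\leq C_n\,P\,r^p\,w_n$ for $n\geq0$ and $p\in\{0,2\}$.
\end{proposition}

\begin{proof}
Let $Q=\partial_\beta\log(\beta\chi_1)$. Differentiate \eqref{eq:first}, and use \eqref{eq:loopbound} and Proposition \ref{prop:size}:
\begin{equation}
\partial_sP\geq\alpha XP-CuQ,\qquad\partial_sQ\leq4\alpha XP+CuQ.\label{eq:cone}
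\end{equation}
The ratio $\rho=Q/P$ therefore satisfies $\partial_s\rho\leq\alpha X(4-\rho)+Cu(\rho+\rho^2)$. When $u$ is small, the condition $\rho\leq9$ is preserved by the flow, and it implies $\partial_s\log P\geq0.9\,\alpha$. We have to show that this condition is met at some time.

Work at $\beta_c$. Let $\partial_H$ be the derivative with respect to an added coupling $H=1_{\{x,-x\}}$, where $x\neq0$. The quantities $P_H=\partial_H\log\chi$ and $Q_H=\partial_H\log\chi_1$ satisfy \eqref{eq:cone} for the same reasons. By \eqref{eq:derivative},
$$P_H=2\chi-2\,G_1(x)/\chi,\qquad Q_H=8\chi-12\,G_2(x)/\chi_1.$$
At time $s_0$, the ratio $Q_H/P_H$ tends to $4$ as $x\to\infty$. So for one fixed large $x$ we have $P_H\geq c\,r^{0.9\alpha}$ for all $s\geq s_0$. By monotonicity $P\geq J_s(x)P_H$, and therefore $P\geq c\,r^{0.9\alpha}$.

If we had $\rho>8$ for all large $s$, \eqref{eq:cone} would give $P\leq Q\leq C\,r^{0.6\alpha}$, which is impossible. So $\rho\leq8$ at arbitrarily large times when $\beta=\beta_c$. At such a time, $\rho\leq9$ for $\beta$ near $\beta_c$, and we take it as the new $s_0$. This proves the first assertion, and the second one for $p=0$ and $n\leq1$.

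For the other cases, differentiate \eqref{eq:flow} in $\beta$. The loop term may still be dropped, since $\partial_\beta\Theta_n\geq0$. By induction,
$$\partial_s\partial_\beta\chi_n^{(p)}\leq(2n+2)\,\alpha X\,\partial_\beta\chi_n^{(p)}+C_n\,P\,r^p\,w_n.$$
As $P$ is increasing, (G) applies as before.
\end{proof}

\section{Logarithmic asymptotics of the residue and of the susceptibility}\label{sec:log}

\subsection{Elimination of the tree terms}
Consider functions $f(k)$ of $(s,\beta)\in\reg$ and of $|k|\leq1/r$. We write $f=O_1(w)$ if $|f|+P^{-1}|\partial_\beta f|\leq Cw$. We write $f=\OO(w)$ if, in addition, $f(k)-f(0)=O_1(w\,r^2|k|^2)$. These estimates can be multiplied. All the functions $G_n$, $\Theta_n$, $\partial_\beta G_n$ and $\partial_\beta\Theta_n$ are even and non-negative. So Section \ref{sec:bounds} and \eqref{eq:loopbound} give
$$g_n=\OO(w_n),\qquad\ell_n=\OO(u\,w_n).$$

In particular, there is a constant $b$ such that $g_0(k)\geq\chi/2$ when $r|k|\leq\E^{-b}$. If only $r|k|\leq1$, apply this at time $s-b$ and use $\partial_sg_0\geq-Cur^\alpha$. After increasing $s_0$ we get $g_0\geq c\,r^\alpha$, and hence $1/g_0=\OO(r^{-\alpha})$.

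We now take $\mu$ rather than $y$ as the variable, as is usual for flow equations \cite{Wet93}. Inverting the series $\mu(y)$, we define $\gamma_n$ by
$$\frac1{g(k;y(\mu))}=\sum_{n\geq0}\gamma_n(k)\,\mu^{2n}.$$
Since $\mu^2=\chi^2y^2+\frac23u\chi^5y^4+\cdots$, the first coefficients satisfy
\begin{equation}
\gamma_0=\frac1{g_0},\qquad g_1=-\chi^2g_0^2\,\gamma_1,\qquad g_2=\chi^4\big(g_0^3\,\gamma_1^2-g_0^2\,\gamma_2\big)+\tfrac23\,u\chi^3g_1.\label{eq:coefficients}
\end{equation}
Note that $\gamma_1(0)=-u$. Finally, put
$$\Omega(q)=\frac{\widehat\varphi(0)}\alpha+\int_0^1\frac{\widehat\varphi(0)-\widehat\varphi(\rho q)}{\rho^{1+\alpha}}\,d\rho=\omega|q|^\alpha+\int_1^\infty\frac{\widehat\varphi(\rho q)}{\rho^{1+\alpha}}\,d\rho.$$
The two expressions agree because of the normalization of $\varphi$. The function $\Omega$ is smooth, even and minimal at $0$, and it equals $\omega$ on the unit sphere. Moreover $\beta r^{-\alpha}\Omega(0)=\tau$ and $\partial_s\big(\beta r^{-\alpha}\Omega(rk)\big)=-j(k)$.

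\begin{lemma}\label{lem:vertices}
On $\reg$, and for $|k|\leq1/r$,
\begin{gather*}
\gamma_0(k)=\nu+\beta r^{-\alpha}\,\Omega(rk)+O_1(u\,r^{-\alpha}),\qquad\gamma_1(k)=-u+O_1(u^2),\\
\gamma_n(k)=O_1(u^{n+1}r^{(n-1)\alpha})\quad(n\geq2),\qquad\partial_\beta u=O(Pu^2).
\end{gather*}
\end{lemma}

\begin{proof}
Integrating \eqref{eq:flow} in $y$ at $k=0$ gives $\partial_s\mu=j(0)\,\mu\,\partial_y\mu-\int_0^y\ell(0;\cdot)$. By the chain rule, at fixed $\mu$,
$$\partial_s\frac1g=-j(k)+\frac1{g^2}\Big(\ell-\frac{\partial_yg}{g(0;y)}\int_0^y\ell(0;\cdot)\Big).$$
Each coefficient of the last term is a polynomial in the $g_i$, the $\ell_i$ and $1/g_0$, evaluated at $k$ or at $0$. To find its order, measure $y$ in units of $(ur^{3\alpha})^{-1/2}$ and $\mu$ in units of $(ur^\alpha)^{-1/2}$. Then all coefficients of $g$ have order $r^\alpha$, and all those of $\ell$ have order $ur^\alpha$. Therefore
$$\partial_s\gamma_n=-j(k)\,1_{n=0}+\OO(u^{n+1}r^{(n-1)\alpha}).$$

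We integrate this from $s_0$ to $s$, at fixed $k$. For $n\geq2$, the weight grows exponentially, so its integral is bounded by a constant times its final value. For $n\leq1$, we integrate the difference of the values at $k$ and at $0$. Its initial value is $O_1(|k|^2)$. Its weight is $u^{n+1}r^{2+(n-1)\alpha}|k|^2$, which grows exponentially because $\alpha<2$. Finally, $\partial_s\partial_\beta u=O(Pu^2)$, and $Pu^2$ grows exponentially as well.
\end{proof}

\subsection{Integration of the flow}

\begin{proposition}\label{prop:log}
There is a constant $A\in(0,\infty)$ such that, as $(s,\beta)\to(\infty,\beta_c)$ in $\reg$,
$$u\sim\frac1{B\alpha s},\qquad\nu=\frac{\delta}{A\,(\alpha s)^{1/3}}\,(1+o(1))+O\Big(\frac{r^{-\alpha}}s\Big).$$
\end{proposition}

\begin{proof}
By \eqref{eq:loopzero}, \eqref{eq:second} and \eqref{eq:coefficients}, we have the exact equations
\begin{equation}
\partial_s\nu=-\int j\,g_0^2\,\gamma_1,\qquad\partial_su=-6\int j\,\big(g_0^3\,\gamma_1^2-g_0^2\,\gamma_2\big).\label{eq:exact}
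\end{equation}
The integrals only involve $|k|\leq1/r$. Put $\zeta=r^\alpha\nu/\beta=\Omega(0)(1/X-1)$. Since $d=2\alpha$, Lemma \ref{lem:vertices} gives
$$\int j\,g_0^3=\frac1{(2\pi)^d\beta^2}\int_{|q|\leq1}\frac{\widehat\varphi(q)}{\Omega(q)^3}\,dq+O(u+|\zeta|).$$
Now $\widehat\varphi=\alpha\Omega-q\cdot\nabla\Omega$, so $2\,\widehat\varphi\,\Omega^{-3}=\mathrm{div}(q\,\Omega^{-2})$. By the divergence theorem, the main term equals $\alpha B_\beta/6$, where $B_\beta$ is \eqref{eq:B} with $\beta$ in place of $\beta_c$. Consequently,
\begin{equation}
\partial_su=-\alpha B_\beta\,u^2\,\big(1+O(u+|\zeta|)\big).\label{eq:odeu}
\end{equation}

Next let $a=-\partial_\beta\nu=(P+(X-1)/\beta)/\chi$, so that $a\asymp Pr^{-\alpha}$. By Lemma \ref{lem:vertices}, $\partial_\beta\gamma_1=O(Pu^2)$ and $\partial_\beta g_0=a\,g_0^2\,(1+O(u+1/P))$. Also $\int j\,g_0^2=O(r^{-\alpha})$. Differentiating the first equation of \eqref{eq:exact} in $\beta$, we find that the main term of $\partial_sa$ is $-2ua\int j\,g_0^3$. More precisely,
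\begin{equation}
\partial_s\log a=-\tfrac13\,\alpha B_\beta\,u\,\big(1+O(u+|\zeta|+1/P)\big).\label{eq:odea}
\end{equation}

We also have $\partial_s\zeta=\alpha\zeta+O(u)$, and $\zeta$ is bounded. Integrating backwards from $T\leq\infty$ gives
\begin{equation}
|\zeta|\leq Cu+C\,\E^{-\alpha(T-s)}.\label{eq:zeta}
\end{equation}
So \eqref{eq:odeu} reads $\partial_s(1/u)=\alpha B_\beta+O(u+\E^{-\alpha(T-s)})$. As $u$ is small, this yields first $u\leq C/s$, and then $1/u=\alpha B_\beta\,s+O(\log s)$. Inserting this in \eqref{eq:odea}, we get
$$\partial_s\log(a\,s^{1/3})=O\big(s^{-2}\log s+s^{-1}\E^{-\alpha(T-s)}\big).$$
The integral of the bound over $[s_1,T]$ is $O(s_1^{-1}\log s_1)$, uniformly in $\beta$. For fixed $s_1$, $a(s_1,\beta)$ is positive and continuous in $\beta$. Hence $a\,(\alpha s)^{1/3}$ has a limit $1/A\in(0,\infty)$ as $(s,\beta)\to(\infty,\beta_c)$ in $\reg$.

Since $X$ is increasing in $\beta$, the region $\reg$ contains the segment from $(s,\beta)$ to $(s,\beta_c)$. We integrate $a$ along it, and use $\nu(s,\beta_c)=O(r^{-\alpha}/s)$, which follows from \eqref{eq:zeta}.
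\end{proof}

On $\reg$ we have $|\nu|\leq Cr^{-\alpha}$, so $T$ is finite when $\delta\neq0$. At time $T$, $|\nu|\asymp r^{-\alpha}$. It follows that, as $\delta\to0$,
\begin{equation}
|\delta|\asymp T^{1/3}\E^{-\alpha T},\qquad\alpha T\sim\big|\log|\delta|\big|,\qquad\nu(T,\beta)\sim\frac{\delta}{A\,|\log|\delta||^{1/3}}.\label{eq:exit}
\end{equation}

\begin{theorem}\label{thm:chi}
For the Ising model with couplings $J$, the susceptibility and the coefficient \eqref{eq:u} of the residue satisfy, as $\beta\uparrow\beta_c$,
$$\chi\sim A\,\frac{|\log(\beta_c-\beta)|^{1/3}}{\beta_c-\beta},\qquad u\sim\frac1{B\,|\log(\beta_c-\beta)|}.$$
\end{theorem}

\begin{proof}
By \eqref{eq:exit}, $X(T)=1-\eta$. By \eqref{eq:lebowitz}, $\chi(s)\leq\chi(T)/\eta$ for all $s\geq T$. Since $\int_T^\infty j(0)\,ds=\tau(T)$, \eqref{eq:treeineq} gives $\chi_n(s)\leq C_n\,w_n(T)$ for $s\geq T$. The quantities $\chi$ and $\chi_1$ are increasing. Hence, by \eqref{eq:loopbound} and \eqref{eq:second},
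$$\E^{\alpha T}\,|\partial_s\nu|+|\partial_s\log u|\leq C\,u(T)\,\E^{-3\alpha(s-T)}\qquad(s\geq T).$$
Therefore $1/\chi(\infty)=\nu(\infty)\sim\nu(T)$ and $u(\infty)\sim u(T)$.
\end{proof}

\section{The equation of state}\label{sec:state}

When $\beta>\beta_c$, the susceptibility of the truncated model may become infinite after time $T$, and cumulants can no longer be used. We show instead that the remaining couplings act as a Curie--Weiss interaction of strength $\tau$. The upper bound is the familiar consequence of the GHS inequality (see \cite{ABF87}). The point is the lower bound, which stays valid at $h=0$. Recall that $m_s$ is the magnetization of the truncated model.

\begin{lemma}\label{lem:meanfield}
Let $s\geq0$, $h\geq0$, $x>0$ and $\eps\in(0,1)$.
\begin{enumerate}[(i)]
\item If $h>0$ and $m_s(h+\tau x)<x$, then $m(\beta,h)\leq x$.
\item If $m_s(h+\tau x)>(1+\eps)^3x$ and $r^\alpha x^2\geq C\eps^{-2}$, then $m(\beta,h)\geq x$.
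\end{enumerate}
\end{lemma}

\begin{proof}
Work on a torus of side $L$ with periodized couplings, for times up to $\log L$. The strict inequalities of the hypotheses hold there when $L$ is large. With primes for derivatives in the field,
$$\partial_sm_s=j(0)\,m_s\,m_s'+\frac\beta2\sum_{v\in\Z^d}\dot J_s(v)\,\kappa(\sigma(0),\sigma(v))'.$$
By the GHS inequality, the derivatives of the covariances are non-positive, and their sum over the torus is $m_s''$. The periodization of $\dot J_s$ is at most $Cr^{-3\alpha}$. So
$$j(0)\,m_sm_s'+Cr^{-3\alpha}\,m_s''\leq\partial_sm_s\leq j(0)\,m_sm_s'.$$

For (i), the function $f(s)=m_s(h+\tau x)$ satisfies $\partial_sf\leq j(0)\,m_s'\,(f-x)$. Hence $f$ stays below $x$, and so does $m_s(h)$. Let $L$, and then $s$, tend to infinity.

For (ii), let $f(s)=\frac1\eps\int_1^{1+\eps}m_s(h+b\tau x)\,db$. Initially $f>(1+\eps)^3x$. By concavity, $m_s(h+b\tau x)\geq f/(1+\eps)$ on the range of integration, and $m_s'(h+\tau x)\leq f/(\tau x)$. As long as $f\geq(1+\eps)^2x$, the term $j(0)\,(m_s-bx)\,m_s'$ is therefore non-negative, and
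$$\partial_sf\geq\frac{Cr^{-3\alpha}}{\eps}\int_1^{1+\eps}m_s''(h+b\tau x)\,db\geq-\frac{Cr^{-3\alpha}}{\eps\,\tau x}\,m_s'(h+\tau x)\geq-\frac{C\,f}{\eps\,r^\alpha x^2}.$$
If the constant in (ii) is large, the total decrease of $\log f$ is at most $\log(1+\eps)$. So $f\geq(1+\eps)^2x$ at all times. In the limit, $m(\beta,h_1)\geq x$ for every $h_1>h$, and we let $h_1\downarrow h$.
\end{proof}

\begin{theorem}\label{thm:state}
Let $\lambda=|\log(|\beta-\beta_c|+h^{2/3})|$, and let $\mathfrak m(\beta,h)$ be the largest root of
\begin{equation}
h=\frac{\beta_c-\beta}{A\,\lambda^{1/3}}\;\mathfrak m+\frac{\mathfrak m^3}{3B\lambda}.\label{eq:state}
\end{equation}
Then $m(\beta,h)\sim\mathfrak m(\beta,h)$ as $(\beta,h)\to(\beta_c,0)$ in any manner, with $h>0$ or with $h=0$ and $\beta>\beta_c$. In particular,
$$m(\beta_c,h)\sim\big(2B\,h\,|\log h|\big)^{1/3},\qquad m(\beta,0)\sim\sqrt{\tfrac{3B}A}\;(\beta-\beta_c)^{1/2}\,|\log(\beta-\beta_c)|^{1/3}.$$
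\end{theorem}

\begin{proof}
Take a sequence $(\beta,h)\to(\beta_c,0)$. Let $s_h$ be the large solution of $h=s^{1/2}r^{-3\alpha/2}$, with $s_h=\infty$ if $h=0$. We stop the flow at $s=\min(T,s_h)$. By \eqref{eq:exit}, $\alpha s\sim\lambda$. At this time, introduce the units
$$m_\star=(u\chi)^{-1/2},\qquad h_\star=m_\star/\chi\asymp s^{1/2}r^{-3\alpha/2}.$$
Passing to a subsequence, we may assume that $X\to X_\infty$ and $h/h_\star\to y_\infty<\infty$. By the choice of $s$, either $y_\infty>0$ or $|X_\infty-1|=\eta$.

We first identify the truncated model. We have $dy/d\mu=\sum_n\gamma_n(0)\mu^{2n}$. In the new units its coefficients are $\chi\,\gamma_n(0)\,m_\star^{2n}$. They equal $1$ and $-1$ for $n=0$ and $n=1$, and they are $O(u)$ for $n\geq2$ by Lemma \ref{lem:vertices}. So the rescaled series $\mu(y)$ converges, coefficient by coefficient, to the inverse of $\mu-\mu^3/3$. These coefficients are the moments of the rescaled measure $\varrho$ of \eqref{eq:stieltjes}, and their limits grow only exponentially. Hence this measure converges weakly to a compactly supported one. It follows that
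$$m_s(y\,h_\star)/m_\star\to\Phi(y),\qquad\text{where }\Phi+\Phi^3/3=y,$$
locally uniformly in $y\geq0$. Indeed, the identity holds near $0$, and the limit is real-analytic.

Let $\xi_\infty\geq0$ be the largest root of $y_\infty=(1-X_\infty)\xi+\xi^3/3$. For $\xi>0$, the difference $\Phi(y_\infty+X_\infty\xi)-\xi$ has the sign of $\xi_\infty-\xi$. We apply Lemma \ref{lem:meanfield} with $x=\xi m_\star$, replacing $h$ by $h+\eps h_\star$ in (i). The condition in (ii) holds because $r^\alpha m_\star^2\asymp1/u\to\infty$. We obtain
\begin{equation}
m(\beta,h)/m_\star\to\xi_\infty.\label{eq:limitm}
\end{equation}
By Proposition \ref{prop:log}, the coefficients of \eqref{eq:state} in the same units tend to $1-X_\infty$ and $1/3$. So $\mathfrak m/m_\star\to\xi_\infty$ as well. This proves the theorem if $\xi_\infty>0$.

If $\xi_\infty=0$, then $y_\infty=0$, $X_\infty=1-\eta$ and $\mathfrak m\sim\chi h/\eta$. By concavity and \eqref{eq:lebowitz}, for each $\eps>0$ we eventually have
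$$\frac{m(\beta,\eps h_\star)}{\eps\,m_\star}\leq\frac{m(\beta,h)}{\chi h}\leq\frac1{1-X}.$$
The proof of \eqref{eq:limitm} applies to the field $\eps h_\star$. It shows that the left-hand side has a limit, which tends to $1/\eta$ as $\eps\to0$.
\end{proof}

\section{Mod-Gaussian convergence in $\leb^1$ and the Ellis--Newman theorem on the torus}\label{sec:torus}

Consider the torus $(\Z/L\Z)^d$, with $N=L^d$ sites, no field, and the periodized couplings $\sum_{n\in\Z^d}J(x+Ln)$. Put $\lambda_N=\frac12\log N=\alpha\log L$. We let $\beta$ depend on $N$ in such a way that
\begin{equation}
A^{-1}\sqrt{BN}\;\lambda_N^{1/6}\,(\beta-\beta_c)\to\theta\in\R.\label{eq:window}
\end{equation}
By \eqref{eq:exit}, $T>\log L$ for $L$ large. When $r\geq L$, $j(k)$ vanishes at all non-zero frequencies of the torus. So the periodic model is \emph{exactly} the model truncated at $s=\log L$, reweighted by the Curie--Weiss factor $\exp(\tau M^2/2N)$. This is the change of measure studied in \cite{MN14}. We mark the quantities of the torus with a tilde.

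\begin{lemma}\label{lem:torus}
At $s=\log L$, one has $\tilde u\sim u$, $\tilde\chi_2\leq Cw_2$ and $\tilde\nu-\nu=o(\sqrt{u/N})$.
\end{lemma}

\begin{proof}
We start from independent spins, by using the couplings $(s-s_0+1)J_{s_0}$ for $s\in[s_0-1,s_0]$. We argue up to the first time, at most $\log L$, at which $|\tilde\chi_n/\chi_n-1|=\eta$ for $n=0$ or $n=1$. Until then, the Gronwall arguments of Proposition \ref{prop:size} apply on the torus with the same weights $w_n$. Indeed, the bound $\tilde X\leq(1+\eta)^2$ leaves enough room in \eqref{eq:margin}. For $p=2$, one replaces the squared distance by the comparable function $L^2\sum_i(1-\cos(2\pi x_i/L))$, whose mean is subadditive under convolution of even laws. So $\tilde\chi_n^{(p)}\leq C\,r^pw_n$.

We compare both models with the free model in $\Lambda=[-L/4,L/4]^d$. The argument is the same on $\Z^d$ and on the torus, so we omit the tildes. Let $\chi_n^\Lambda(x)$ be the analogue of $\chi_n$ in $\Lambda$, rooted at $x$, and equal to $0$ outside $\Lambda$. Put
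$$e_n(x)=1-\chi_n^\Lambda(x)/\chi_n\in[0,1],\qquad e=\max(e_0,e_1).$$
The tree terms of $\partial_s\chi_n^\Lambda(x)$ are
$$\sum_{i+l=n}\frac{2n+1}{2l+1}\sum_{v,v'}G_i^\Lambda(x,v)\,\beta\dot J_s(v-v')\,\chi_l^\Lambda(v').$$
By Theorem \ref{thm:sign}, the loop term is smaller in $\Lambda$ than in the ambient model, and $\chi_n$ is increasing in $s$. Let $\Pi_i$ be the probability measure proportional to $G_i*\dot J_s$. Subtracting the two equations gives, for $n\leq1$,
\begin{equation}
\partial_se_n\leq4\,j(0)\chi\,\Big(e+\max_{i\leq1}\,\Pi_i*e+C(r/L)^{60}\Big).\label{eq:boundary}
\end{equation}
The last term accounts for the periodization of the couplings inside $\Lambda$.

Let $D(x)$ be the distance from $x$ to the complement of $\Lambda$. Put $W=(Rr/D)^{60}$, where $R$ is a large constant, and $\bar W=\min(1,W)$. The moment of order $60$ of $\Pi_i$ is $O(r^{60})$. Separating the jumps longer than $D(x)/100$, we get $\Pi_i*\bar W\leq3\bar W$. Also $C(r/L)^{60}\leq\bar W$ for $r\leq r_1=L(\log L)^{-1/4}$.

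On $[s_0-1,s_0]$, Gronwall's lemma and \eqref{eq:boundary} give $e\leq C\bar W$. After enlarging $R$, we thus have $e<W$ on $\Lambda$ at time $s_0$. Afterwards $j(0)\chi\leq2$. At a first contact $e_n(x)=W(x)$, \eqref{eq:boundary} would give $\partial_se_n(x)\leq40\,W(x)<\partial_sW(x)$, which is impossible. Taking $x=0$ in both models, we conclude that
$$\tilde\chi_n/\chi_n=1+O\big((r/L)^{60}\big)\qquad(n\leq1,\ r\leq r_1).$$

For $r_1\leq r\leq L$, \eqref{eq:second} gives $\partial_s\nu=O(ur^{-\alpha})$ and $\partial_s\log u=O(u)$ in both models, with $u\asymp1/\log L$. Hence $\tilde u/u=1+O(u\log\log L)$, and
$$|\tilde\nu-\nu|\leq C\,u\,r_1^{-\alpha}\leq C\,u^{1-\alpha/4}N^{-1/2}=o(\sqrt{u/N}).$$
In particular, the stopping condition is never met.
\end{proof}

\begin{theorem}\label{thm:torus}
Under \eqref{eq:window}, the total magnetization $M_N$ of the periodic model satisfies, in law,
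$$\frac{M_N}{N^{3/4}\,(B\lambda_N)^{1/4}}\;\rightharpoonup\;\frac{\psi(x)\,dx}{\int_\R\psi},\qquad\psi(x)=\exp\Big(\frac{\theta x^2}2-\frac{x^4}{12}\Big).$$
At $\beta_c$, the limit is the Ellis--Newman law.
\end{theorem}

\begin{proof}
In the model truncated at $s=\log L$, let $Z=M/(N\tilde\chi_1)^{1/4}$. Its variance is $v_N=\sqrt{N/\tilde u}\,/\tilde\chi\asymp u^{-1/2}$. The Curie--Weiss factor equals $\exp(Z^2/2t_N)$, where $t_N=v_N/\tilde X$. By Proposition \ref{prop:log} and Lemma \ref{lem:torus}, $\tilde X\to1$ and
$$v_N-t_N=-\tilde\nu\,\sqrt{N/\tilde u}\,/\tilde X\to\theta.$$
Put $f_N(z)=\log\esper[\E^{zZ}]-v_Nz^2/2$. By \eqref{eq:LY},
$$\Big|f_N(z)+\frac{z^4}{12}\Big|\leq\frac{N\tilde\chi_2\,z^6}{30\,(N\tilde\chi_1)^{3/2}}\leq C\sqrt u\,z^6.$$
So $Z$ converges in the mod-Gaussian sense, with parameters $t_N$ and residue $\psi$.

By \eqref{eq:LY} again, $f_N$ is a concave function of $z^2$. For fixed $R$ and large $N$, it follows that $f_N(z)\leq-R^2z^2/13$ when $|z|\geq R$. Taking $R$ large, we see that the convergence holds in $\leb^1$. By \cite[Theorem 6]{MN14}, under the reweighted measure, $Z/t_N=\tilde X\,\tilde u^{1/4}\,M_N/N^{3/4}$ converges in law to the density $\psi/\int\psi$. Finally, $\tilde u\sim1/(B\lambda_N)$.
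\end{proof}

\begin{remark}
The window $N^{-1/2}(\log N)^{-1/6}$, the normalization and the limit law are those conjectured for the nearest-neighbor model in dimension four in \cite[Conjecture 1.5]{LPS24}.
\end{remark}

\section{Vanishing of the fourth cumulant: the random current method}\label{sec:currents}

In this appendix we prove Lemma \ref{lem:trivial}. The idea is that of \cite{AD21}: two clusters which meet do so many times, so that the tree bound is wasteful. Since no rate is required, a second moment estimate is enough.

\subsection{Clusters of double currents}
In a finite box $\Lambda$, write $G(x,y)=S(x,y)$. A current with set of sources $U$ is a function $\mathbf n$ from pairs of sites to non-negative integers, whose vertices of odd degree are the elements of $U$. It is sampled with weight $\prod_e(\beta J_s(e))^{\mathbf n_e}/\mathbf n_e!$. Let $\clu^{U,V}(o)$ be the cluster of $o$ in the sum of two independent currents with sources $U$ and $V$. We abbreviate $\{x\}\triangle\{y\}$ as $xy$. We use three facts from \cite{Aiz82} and \cite[Section 3 and Appendix A]{AD21}.
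\begin{enumerate}[(i)]
\item For two independent clusters,
$$S(x,y,z,t)\leq2\,G(x,y)\,G(z,t)\;\proba\big[\clu^{xy,\emptyset}(x)\cap\clu^{zt,\emptyset}(z)\neq\emptyset\big].$$
\item (Switching.) For $\clu=\clu^{xy,\emptyset}(x)$ and any function $F$,
$$G(x,y)\,\esper[1_{o\in\clu}\,F(\clu)]=G(o,x)\,G(o,y)\,\esper[F(\clu^{ox,oy}(o))].$$
\item If $p^{U,V}$ is the probability that $\clu^{U,V}(o)$ meets a given set $E$, then
$$p^{ox,\emptyset}\leq p^{ox,oy}\leq p^{ox,\emptyset}+p^{oy,\emptyset}.$$
\end{enumerate}
To see (iii), condition on the set $\Lambda'$ of sites not connected to $E$. Let $\rho_x=G^{\Lambda'}(o,x)/G(o,x)\in[0,1]$, with $\rho_x=0$ unless $o,x\in\Lambda'$. Then $1-p^{ox,\emptyset}=\esper[\rho_x]$ and $1-p^{ox,oy}=\esper[\rho_x\rho_y]$, the expectations being over two currents without sources. It remains to use $\rho_x+\rho_y-1\leq\rho_x\rho_y\leq\rho_x$.

Given $o$, choose $x$ and $y$ independently with law $G(o,\cdot)/\chi^\Lambda(o)$. Call $\clu^{ox,oy}(o)$ a \emph{two-sided} cluster, and $\clu^{ox,\emptyset}(o)$ a \emph{one-sided} cluster. Let $I_o$ be the intersection of two independent two-sided clusters. In (i), write the indicator of a non-empty intersection $I$ as $\sum_{o\in I}1/|I|$, and then apply (ii) twice:
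\begin{equation}
\sum_{x,y,z,t\in\Lambda}S(x,y,z,t)\leq2\sum_{o\in\Lambda}\chi^\Lambda(o)^4\;\esper\big[1/|I_o|\big].\label{eq:rooted}
\end{equation}

Let $\clu$ be one-sided, and let the distance from $o$ to the complement of $\Lambda$ tend to infinity. Since $\chi<\infty$, (ii) and the upper bound in (iii) give, for fixed $v$ and $v'$,
\begin{equation}
\begin{gathered}
\proba[o+v\in\clu]\to G_0(v),\\
\limsup\,\proba[o+v\in\clu,\ o+v'\in\clu]\leq G_0(v-v')\,\big(G_0(v)+G_0(v')\big).
\end{gathered}\label{eq:moments}
\end{equation}
Moreover, $G_0\to G_c$ pointwise as $(s,\beta)\to(\infty,\beta_c)$. Indeed, $\beta J_s\to\beta_cJ$ in $\ell^1$, so every limit of the corresponding states is the unique Gibbs measure at $\beta_c$.

\subsection{A second moment over many scales}
For finitely supported functions $f,f'\geq0$, put
$$\mathcal E(f,f')=\sum_{v,v'}f(v)\,f'(v')\,G_c(v-v')^2\,\big(G_c(v)+G_c(v')\big)^2.$$

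\begin{lemma}\label{lem:weights}
Suppose that $\sum G_c^2=\infty$. For every finite set $E$ and every $\eps>0$, there is a finitely supported $f\geq0$, vanishing on $E$, such that $\sum fG_c^2\geq1-\eps$ and $\mathcal E(f,f)\leq1+\eps$.
\end{lemma}

\begin{proof}
For an integer $R$, let $f_R(v)$ be proportional to $\prod_i(1-|v_i|/R)_+$, with $\sum f_RG_c^2=1$. Then $f_R\to0$ uniformly as $R\to\infty$. Both $f_R$ and $G_c^2$ are positive definite, so their convolution is maximal at $0$, where it equals $1$. By Minkowski's inequality,
$$\mathcal E(f_R,f_{R'})^{1/2}\leq\Big(\sum f_R\,G_c^2\;(f_{R'}*G_c^2)\Big)^{1/2}+\Big(\sum f_{R'}\,G_c^2\;(f_R*G_c^2)\Big)^{1/2}.$$
Both sums are at most $1$. For fixed $R$, the second one tends to $0$ as $R'\to\infty$. Indeed, the probability measure $f_{R'}G_c^2$ escapes to infinity, where $f_R*G_c^2$ vanishes.

We can therefore choose $R_1<\cdots<R_n$, with $R_1$ as large as we wish, such that $\mathcal E(f_{R_i},f_{R_l})\leq1+1/n$ for $i\neq l$. The average of the $f_{R_i}$ has $\mathcal E\leq1+4/n$. We take $n$ and $R_1$ large, and set this average to zero on $E$.
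\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:trivial}]
Fix an integer $n$. By Lemma \ref{lem:weights}, there are functions $f_1,\ldots,f_n$ with disjoint finite supports $E_1,\ldots,E_n$ such that
$$\Big(\sum f_iG_c^2\Big)^2>(1-n^{-2})\,\mathcal E(f_i,f_i).$$
Take $(s,\beta)$ close to $(\infty,\beta_c)$, and then $o$ far from the complement of $\Lambda$. For two independent one-sided clusters $\clu$ and $\clu'$, apply the second moment inequality to $\sum_vf_i(v)\,1_{o+v\in\clu\cap\clu'}$. By \eqref{eq:moments}, $\clu\cap\clu'$ meets $o+E_i$ with probability at least $1-n^{-2}$.

By the lower bound in (iii), used for one cluster conditionally on the other, the same is true of $I_o$. Hence $|I_o|\geq n$ with probability at least $1-1/n$, and $\esper[1/|I_o|]\leq2/n$. Divide \eqref{eq:rooted} by $|\Lambda|$ and let $\Lambda$ increase to $\Z^d$. This gives $2\chi_1\leq2\chi^4\cdot2/n$, that is, $u\leq2/n$.
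\end{proof}

\end{document}
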